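\documentclass{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\e}{e}
\newcommand{\E}{\mathbb E}
\newcommand{\s}{\mathsf s}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Err}{\operatorname{Err}}

\title{Thue--Morse along sequences of superpolynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Thue--Morse sequence is normal along $\lfloor n^{(\log\log n)^c}\rfloor$ for $0<c<1/50$. The same holds for the sum of digits in any base $q$, reduced modulo any integer coprime to $q-1$. These index sequences grow faster than every polynomial.

The result comes from an analogue of Weyl's inequality for the sum of digits that is uniform in the degree. Along a polynomial of degree $d$ it saves a factor $x^{-\sigma}$, where $\log(1/\sigma)$ is polynomial in $d$ and the implied constant is absolute. Thus the equidistribution asked for in Gelfond's third problem holds for degrees as large as a power of $\log\log x$. The main tool is a covering lemma, related to sets with many differences and few sums. It removes almost all digits by polynomially many applications of the Cauchy--Schwarz inequality.
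\end{abstract}

\tableofcontents

\section{Introduction}
The \textsc{Thue--Morse} sequence
\[\mathsf t=\mathtt{0110100110010110}\cdots\]
records the parity of the number of ones in the binary expansion of $n$. We show that, for $0<c<1/50$, every binary word of length $\ell$ occurs with frequency $2^{-\ell}$ in the subsequence
\[n\mapsto\mathsf t\bigl(\lfloor n^{(\log\log n)^c}\rfloor\bigr).\]
Only $y^{o(1)}$ of the integers below $y$ occur as indices here. The number of digits of the $n$-th index exceeds every fixed multiple of the number of digits of $n$, and each of these digits affects the value of $\mathsf t$.

Let $\s_q(n)$ be the sum of the digits of $n$ in base $q\ge2$, and let $m\ge2$ be coprime to $q-1$. \textsc{Gelfond}~\cite{Gelfond} proved that $\s_q\bmod m$ is equidistributed along arithmetic progressions. The third of his problems asks for the distribution along a polynomial. \textsc{Mauduit} and \textsc{Rivat}~\cite{MR} solved it for the squares. \textsc{Drmota}, Mauduit, and Rivat~\cite{DMR19} proved that $\mathsf t(n^2)$ is \emph{normal}, which means that all words of a given length have the same frequency, and they conjectured this for higher degrees. Equidistribution along a polynomial of degree $d$ is known in bases that are large in terms of $d$, by~\cite{DMR11} and by recent work of Drmota, \textsc{M\"ullner}, and Rivat~\cite{DMuR}.

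Our starting point is the theorem of \textsc{Spiegelhofer}~\cite{Cubes} that $\mathsf t(n^3)$ is equidistributed. His proof first reduces the problem to a linear one. It then removes windows of digits one after another, as in his work~\cite{Level} on the level of distribution of $\mathsf t$. The linearization is specific to degree three. M\"ullner and \textsc{Shubin}~\cite{MS} have developed the removal of windows further. They also report a very recent preprint, their reference~[35], which claims a full solution of Gelfond's third problem. We have not seen that preprint and do not use it, and we claim no priority for polynomials of fixed degree.

The subject of this paper is what happens when the degree grows. For distribution modulo one this is a classical question. Weyl's inequality saves an exponent of about $2^{-d}$ in degree $d$, and Vinogradov's method saves a negative power of $d$. Estimates that are uniform in $d$ lead to equidistribution modulo one for functions of superpolynomial growth (\textsc{Karatsuba}~\cite{Kar71}), and to the frequencies of blocks of digits in the values of such functions (\textsc{Madritsch}, \textsc{Thuswaldner}, and \textsc{Tichy}~\cite{MTT}). These results control only a few digits at a time. We know of no earlier result on $\s_q\bmod m$ along such a function.

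\section{The main results}
\begin{theorem}\label{thm_super}
Let $q,m\ge2$ with $\gcd(m,q-1)=1$. Let $0<c<1/50$ and $A(n)=(\log\log n)^c$. Then both sequences
\[\bigl(\s_q(\lfloor n^{A(n)}\rfloor)\bmod m\bigr)_{n\ge3}
\qquad\text{and}\qquad
\bigl(\s_q(n^{\lfloor A(n)\rfloor})\bmod m\bigr)_{n\ge3}\]
are normal.
\end{theorem}

Throughout the paper, $C_0$ is a sufficiently large absolute integer constant. For an integer $d\ge2$ we put
\[D=C_0d,\qquad \delta=D^{-32}.\]

\begin{theorem}\label{thm_poly}
Let $q,m,d\ge2$ with $\gcd(m,q-1)=1$, and let $\ell\ge1$ and $x\ge1$. Let $P$ be a polynomial of degree $d$ with $P(\mathbb N)\subseteq\mathbb N$, whose coefficients are at most $x^{\delta/2}$ in absolute value. For all integers $r_0,\dots,r_{\ell-1}$,
\[
\#\bigl\{n<x:\s_q(P(n+\nu))\equiv r_\nu\bmod m\text{ for }0\le\nu<\ell\bigr\}
=\frac{x}{m^\ell}+O(x^{1-\sigma}),
\]
where $\sigma=m^{-2}(q\ell)^{-D^{50}}$. The implied constant is absolute.
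\end{theorem}

For fixed $q,m,\ell$ and $c<1/50$, this is an asymptotic formula in the whole range $d\le(\log\log x)^c$. Both theorems follow from an estimate for exponential sums along functions that are close to a monomial.

\begin{proposition}\label{prp_main}
Let $q,d\ge2$ and $1\le\ell\le N$ be integers. Suppose that $f(Nt)=X(t^\beta+\rho(t))$ for $1/2\le t\le3$, where $\rho$ is real and $D$ times continuously differentiable, and
\begin{equation}\label{eq_hyp}
\begin{gathered}
N^{2-\delta}\le X\le N^{d+\delta},\qquad |\beta|\le d+1,\qquad |\beta-i|\ge\delta\quad(i=0,\dots,d-1),\\
|\rho^{(k)}(t)|\le e^{-D^3}\quad(0\le k\le D).
\end{gathered}
\end{equation}
Let $\alpha_0,\dots,\alpha_{\ell-1}$ be real numbers with $\gamma=\norm{(q-1)\alpha_{\ell-1}}>0$, and put
\[
g(n)=\e\Bigl(\sum_{0\le\nu<\ell}\alpha_\nu\,\s_q(\lfloor f(n+\nu)\rfloor)\Bigr),\qquad
\sigma=\gamma^2(q\ell)^{-D^{50}}.
\]
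Then, for every interval $I_0\subseteq(N,2N]$,
\[
\Bigl|\sum_{n\in I_0}g(n)\Bigr|\le3N^{1-\sigma}+2\ell\mathcal E,
\quad\text{where}\quad
\mathcal E=\#\{N<n\le2N:\norm{f(n)}<N^{-\delta}\}.
\]
\end{proposition}

The term $\mathcal E$ accounts for the discontinuity of the integer part. It vanishes for $f=P+1/2$ when $P$ is integer valued.

\subsection{Notation}
We write $\e(\theta)=\exp(2\pi i\theta)$. The fractional part of $\theta$ is $\{\theta\}$, and $\norm\theta$ is the distance from $\theta$ to $\mathbb Z$. By $\s^\lambda(\theta)$ we denote the sum of the first $\lambda$ digits of $\{\theta\}$ in base $q$. Averages are denoted by $\E$. In particular, $\E_x$ and $\E_n$ are averages over the integers in $(N,2N]$. The Taylor coefficients of $f$ are $f_k=f^{(k)}/k!$. Up to the end of the proof of Theorem~\ref{thm_poly}, implied constants are absolute and independent of $C_0$. We use freely that $D$ and $D/d$ are large.

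\subsection{Description of the proof}
\subsubsection{Overview}
We expand $f(n)$ in a large base $G=q^\kappa$, so that its digits fall into $J$ blocks. We then write
\[n=x+M\bigl(y_1G^{a_1}+\dots+y_KG^{a_K}\bigr)\]
with short variables $y_i$. A block that is independent of at least one $y_i$ disappears after $K$ applications of the Cauchy--Schwarz inequality. Removing digits by shifts that leave them unchanged is an idea of Mauduit and Rivat~\cite{MR}. Its use for many windows is due to Spiegelhofer~\cite{Level,Cubes}.

The difficulty for nonlinear $f$ is that the variables get multiplied together. By Taylor's formula, block $b$ is independent of $y_i$ if the numbers $f_k(x)M^j$ have runs of zeros at all the blocks
\begin{equation}\label{eq_positions}
b-a_i-a_{i_2}-\dots-a_{i_j}\qquad(1\le i_2,\dots,i_j\le K).
\end{equation}
This seems to require far more than $J$ conditions, and we can afford only a small fraction of $J$. However, the positions~\eqref{eq_positions} belonging to different $b$ may coincide. Lemma~\ref{lem_cover} chooses $i=\iota(b)$ so that only $O(d^3J(\log K)/K)$ positions occur in all. Hence $K$ can be a fixed power of $d$. There is no induction on the degree, and this is the source of the uniformity.

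\subsubsection{The three main steps}
Sections~\ref{sec_lemmas} and~\ref{sec_sums} contain the tools. The main argument has three steps.
\begin{itemize}
\item[I.] \emph{Prescribing zeros} (Section~\ref{sec_weight}). We construct a weight $W(x,M)\ge0$ that is supported on pairs with the required zeros. Its mean over $M$ is close to $1$ for almost every $x$, so inserting it costs almost nothing.
\item[II.] \emph{Discarding blocks} (Section~\ref{sec_discard}). The Cauchy--Schwarz inequality removes all blocks except for $O(d^2)$ short runs. One of these, the \emph{test run}, is kept on purpose.
\item[III.] \emph{Isolating the test run} (Section~\ref{sec_test}). For a suitable position of this run, the digits of $f(x)$ in it are independent of everything else that remains. Averaging over them gives cancellation, which comes from the carries.
\end{itemize}
Section~\ref{sec_finish} combines the steps and deduces the theorems.

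\section{Lemmas}\label{sec_lemmas}
The first lemma is the combinatorial core of the proof. \textsc{Haight}~\cite{Haight} found sets whose difference set is everything while their multiple sumsets are small; see also \textsc{Ruzsa}~\cite{Ruzsa}. We need a variant for two sets, one of which has size polynomial in $d$. It uses lattice points in a simplex, as in the work of \textsc{Hennecart}, \textsc{Robert}, and \textsc{Yudin}~\cite{HRY}, and a standard covering by random translates.

\begin{lemma}[Covering lemma]\label{lem_cover}
Let $d\ge2$, $K\ge3$ and $J\ge(2dK)^{K+1}$ be integers, and put $a_i=(2dK)^i$. There is a map $\iota:\{1,\dots,J\}\to\{1,\dots,K\}$ such that the sets
\[
Z_j=\{b-a_{\iota(b)}-a_{i_2}-\dots-a_{i_j}:1\le b\le J,\ 1\le i_2,\dots,i_j\le K\}
\]
satisfy $|Z_1|+\dots+|Z_d|\ll d^3J(\log K)/K$.
\end{lemma}
\begin{proof}
Put $n=dK$. Let $\Sigma_r$ be the set of sums of $r$ of the numbers $a_1,\dots,a_K$, repetitions allowed. Let $E$ be the set of numbers $\sum x_ia_i$ in which one $x_i$ equals $-1$, while the others are nonnegative integers with sum $n$. These numbers are distinct because $n+2\le2dK$. Therefore $|E|=K\binom{n+K-2}{K-2}$. Also $E\subseteq[-J,J]$. For $r\le n+d$,
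\[
|\Sigma_r|\le\binom{n+d+K-1}{K-1}
\le\Bigl(1+\frac dn\Bigr)^{K-1}\frac{n+K-1}{K-1}\binom{n+K-2}{K-2}\ll\frac dK|E|.
\]
Form a random set $L$ by selecting each integer of $[-J,2J]$ independently with probability $p=d(\log K)/|E|$.

If $b+E$ meets $L$, then $b-a_i\in L-\Sigma_n$ for some $i$, and we put $\iota(b)=i$. The contribution of all such $b$ to $Z_j$ lies in $L-\Sigma_{n+j-1}$. A given $b$ fails to have this property with probability at most $K^{-d}$. In that case we put $\iota(b)=1$, and $b$ contributes at most $K^{d-1}$ elements to $Z_j$. The expectation of $|Z_j|$ is therefore
\[\ll Jp\,\frac dK|E|+\frac JK\ll\frac{d^2J\log K}K.\qedhere\]
\end{proof}

The next lemma is a standard consequence of Vinogradov's method. We include the proof because the dependence on the degree matters.

\begin{lemma}\label{lem_weyl}
Let $H\ge1$ be an integer and $\Lambda\ge\max(H^{D^{-40}},e^{D^5})$. If
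\[\Bigl|\sum_{1\le v\le H}\e(\theta_1v+\dots+\theta_Dv^D)\Bigr|\ge H/\Lambda,\]
then there is a positive integer $r\le\Lambda^{D^6}$ with $\norm{r\theta_l}\le\Lambda^{D^6}H^{-l}$ for $1\le l\le D$.
\end{lemma}
\begin{proof}
Let $\tau\ge1$ be an integer and $s=D\tau$. Let $\mathcal J$ be the number of solutions in integers $1\le v_i\le L$ of the system $\sum_{i\le s}(v_i^l-v_{s+i}^l)=0$, $1\le l\le D$. Vinogradov's mean value theorem, in the explicit form of~\cite[Chapter~VI]{KarBook}, gives
\[
\mathcal J\le\exp\bigl(O(D^2\tau\log(D\tau))\bigr)L^{2s-D(D+1)/2+\Delta},
\qquad\Delta=\tfrac12D(D+1)(1-1/D)^\tau.
\]
Take $\tau=\lceil50D\log D\rceil$, so that $\Delta\le D^{-48}$. Put $L=\lfloor(H/4\Lambda)^{1/2}\rfloor$ and $R=\Lambda^{9s^2}$. We may assume $\Lambda^{D^6}<H^D$, since otherwise $r=1$ works. Then $R\le L$.

Shifting the variable of summation by $uv$, where $1\le u,v\le L$, changes the sum by at most $H/2\Lambda$. Hence there is a point $v_0\in[1,H]$ at which the Taylor coefficients $\theta_l'$ of the phase satisfy
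\[\Bigl|\E_{u,v\le L}\e\Bigl(\sum_l\theta_l'u^lv^l\Bigr)\Bigr|\ge\frac1{2\Lambda}.\]
The system above has at most $\mathcal J$ solutions for any right hand side. Two applications of H\"older's inequality therefore give
\[
(2\Lambda)^{-4s^2}\le\frac{\mathcal J^2}{L^{4s}}\prod_{l=1}^D\ \sum_{|\mu|\le sL^l}\Bigl|\sum_{|\lambda|\le sL^l}\e(\theta_l'\lambda\mu)\Bigr|.
\]
If each factor is replaced by its trivial bound $(3sL^l)^2$, the right hand side is at most $\Lambda^2$.

Fix $l$ and put $Z=sL^l$. By Dirichlet's theorem there is a reduced fraction $a/r_l$ with $r_l\le Z^2/R$ and $|r_l\theta_l'-a|\le R/Z^2$. The usual estimate for sums of geometric series bounds the $l$-th factor by
\[O\bigl(Z^2(r_l^{-1}+Z^{-1}+r_lZ^{-2})\log2Z\bigr).\]
Since $\log2Z\le\Lambda$, the inequality $r_l>R$ would give $(2\Lambda)^{-4s^2}\ll\Lambda^3/R$, which is false. Thus $r=r_1\cdots r_D\le R^D$, and $\norm{r\theta_l'}\le R^DL^{-2l}$ for all $l$.

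Finally, $\theta_l=\sum_{j\ge l}\binom jl\theta_j'(-v_0)^{j-l}$ and $L^2\ge H/16\Lambda$. It follows that
\[\norm{r\theta_l}\le2^{D+1}(16\Lambda R)^DH^{-l}\le\Lambda^{D^6}H^{-l}.\qedhere\]
\end{proof}

The following box norm inequality is well known from multiparty communication complexity~\cite{BNS} and from the theory of Gowers norms. It is proved by applying the Cauchy--Schwarz inequality once in each variable.

\begin{lemma}\label{lem_box}
Let $\Psi,g_1,\dots,g_K$ be complex functions of $y=(y_1,\dots,y_K)$ on a product of finite sets. Suppose that $|g_i|\le1$ and that $g_i$ does not depend on $y_i$. Then
\[
\bigl|\E_y\Psi(y)g_1(y)\cdots g_K(y)\bigr|^{2^K}\le\E_{y^0,y^1}\prod_{\omega\in\{0,1\}^K}\mathcal C^{|\omega|}\Psi(y^\omega).
\]
Here $y^\omega=(y_i^{\omega_i})_i$, $|\omega|=\sum\omega_i$, and $\mathcal C$ is complex conjugation. The right hand side is real and nonnegative.
\end{lemma}

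The next lemma is the source of the cancellation. It takes the place of \textsc{Konieczny}'s estimate~\cite{Konieczny} for the Gowers norms of $\mathsf t$. Given $K\ge1$, let $p$ be the least integer with
\begin{equation}\label{eq_p}
q^{p-2}>3(K+\ell).
\end{equation}
A \emph{segment} is a set $\{j+1,\dots,j+p\}$ of digit positions after the point. The \emph{value} of a real number $\theta$ on this segment is $\lfloor q^p\{q^j\theta\}\rfloor$.

\begin{lemma}[Isolating a carry]\label{lem_carry}
Let $\alpha_\nu$ and $\gamma$ be as in Proposition~\ref{prp_main}. For real $\Delta_0,\dots,\Delta_K$, put
\begin{equation}\label{eq_Gamma}
\Gamma=\int_0^1\e\Bigl(\sum_{\omega\in\{0,1\}^K}\sum_{0\le\nu<\ell}(-1)^{|\omega|}\alpha_\nu\,\s^\lambda\Bigl(\theta+\nu\Delta_0+\sum_{i=1}^K\omega_i\Delta_i\Bigr)\Bigr)\,d\theta.
\end{equation}
Suppose that $\{1,\dots,\lambda\}$ contains $w$ disjoint segments on which all of $\Delta_0,\dots,\Delta_K$ have the value $2$. Then $|\Gamma|\le(1-2\gamma^2q^{-p})^w$.
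\end{lemma}
\begin{proof}
For $\pi=(\nu,\omega)$, write $e_\pi=\nu\Delta_0+\sum\omega_i\Delta_i$. Consider one of the $w$ segments. There $q^p\{q^j\Delta_i\}\in[2,3)$ for all $i$, so the numbers $v_\pi=q^p\{q^je_\pi\}$ are less than $3(K+\ell)$. The largest of them belongs to $\pi^*=(\ell-1,(1,\dots,1))$, and it exceeds all the others by at least $2$.

Call the segment \emph{active} if the value of $\theta$ on it is one of the four numbers
\[aq^{p-2}+b,\qquad a\in\{0,q-1\},\quad b\in\{0,b^*\},\quad\text{where }b^*=q^{p-2}-\lfloor v_{\pi^*}\rfloor.\]
Consider the addition $\theta+e_\pi$ on an active segment. Whether or not a carry arrives from the right, a carry enters the first two positions of the segment exactly when $b=b^*$ and $\pi=\pi^*$. No carry leaves the segment.

Let $\theta$ be uniformly distributed. Condition on the set of active segments and on all digits of $\theta$ outside them. The pairs $(a,b)$ are then independent and uniform. Since no carry leaves an active segment, each pair affects the digits of $\theta+e_\pi$ only in its own segment. Up to a factor of modulus one, the conditional expectation of the integrand is thus a product of terms $\frac14\sum_{a,b}\e(\phi(a,b))$, one for each active segment.

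Only the first two digits of $\theta+e_{\pi^*}$ in the segment contribute to the second difference of $\phi$. Hence
\begin{align*}
\phi(q-1,b^*)-\phi(q-1,0)-\phi(0,b^*)+\phi(0,0)
&=\pm\alpha_{\ell-1}\bigl(\s_q(q)-\s_q(q-1)-\s_q(1)\bigr)\\
&=\mp(q-1)\alpha_{\ell-1}.
\end{align*}
So two of the four phases are at distance at least $\gamma/2$ modulo one. Each term therefore has modulus at most $\frac12(1+\cos(\pi\gamma/2))\le1-\gamma^2/2$. The segments are active independently, each with probability $4q^{-p}$, and the lemma follows.
\end{proof}

We also use the Fej\'er kernel $\mathcal K_R(\theta)=\sum_{|h|<R}(1-|h|/R)\e(h\theta)$, where $R\ge1$ is an integer. It is nonnegative, its coefficients sum to $R$, and
\begin{equation}\label{eq_fejer}
\mathcal K_R(\theta)\ge R/3\quad\text{if }\norm\theta\le1/(2R),\qquad
\int_{\norm\theta\ge\varepsilon}\mathcal K_R(\theta)\,d\theta\ll\frac1{R\varepsilon}.
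\end{equation}
Consequently, for any real function $\Phi$, the proportion of $x$ with $\norm{\Phi(x)}\le1/(2R)$ is at most
\begin{equation}\label{eq_count}
3/R+3\max_{0<h<R}|\E_x\e(h\Phi(x))|.
\end{equation}

\section{Estimating sums with a smooth phase}\label{sec_sums}
\subsection{Choosing the parameters}
From now on the hypotheses of Proposition~\ref{prp_main} are in force. Its conclusion is trivial if $\sigma\log N\le1$. We therefore assume
\begin{equation}\label{eq_large}
\log N\ge\gamma^{-2}(q\ell)^{D^{50}}.
\end{equation}
Define
\begin{gather*}
B=N^{D^{-32}},\qquad Q=N^{D^{-19}},\qquad U=\lfloor N^{D^{-14}}\rfloor,\qquad\Lambda_0=B^{20D^6},\\
K=D^{38},\qquad J=(2dK)^{2K},\qquad\kappa=\Bigl\lceil\frac{(d+1)\log_qN}J\Bigr\rceil,\qquad G=q^\kappa,\qquad Y=\lfloor G^{1/(2d)}\rfloor.
\end{gather*}
Take $a_i$ and $\iota$ from Lemma~\ref{lem_cover}. We have $J=a_K^2\le2^{D^{39}}$ and
\begin{equation}\label{eq_sizes}
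N^{1/J}\le G\le N^{(d+2)/J},\qquad G^{a_K+K+10}\le B^{1/2},\qquad\Lambda_0^{D^6}\le Q^{1/10}.
\end{equation}
By~\eqref{eq_large}, $\log G\ge(q\ell)^{D^{49}}$. Thus any factor bounded by $(q\ell)^{D^{45}}$ is smaller than $G^{1/D}$. This applies to $J$, $2^K\ell$ and $e^{D^5}$, and we absorb such factors without comment.

The hypotheses~\eqref{eq_hyp} show that $f>0$ and that
\begin{equation}\label{eq_deriv}
|f^{(k)}|\le e^{D^2}XN^{-k}\quad(0\le k\le D),\qquad|f_2|\ge XN^{-2}/B.
\end{equation}
The symbol $\E_M$ denotes the average over the integers $1\le M\le U$. The symbol $\E_y$ denotes the average over $y\in\{0,\dots,Y-1\}^K$. We put
\[u(y)=y_1G^{a_1}+\dots+y_KG^{a_K},\qquad\text{so that}\quad u(y)+\ell\le B.\]

\subsection{Linear combinations of Taylor coefficients}
\begin{lemma}\label{lem_test}
Let $1\le l\le d+1$ and $Q^{1/2}\le F\le N^lQ^{-1/2}$. Let $\Phi$ be a real function on $[N,3N]$ with $|\Phi^{(j)}|\le BFN^{-j}$ for $j\le4l+1$. Let $\varepsilon$ be the proportion of integers $x\in(N,2N]$ with $|\Phi^{(l)}(x)|<\Lambda_0^{-D}FN^{-l}$. Then
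\[|\E_x\e(\Phi(x))|\ll\varepsilon+1/\Lambda_0.\]
\end{lemma}
\begin{proof}
Put $H=\lfloor NF^{-1/(2l)}\rfloor\le N/\Lambda_0$. With an error $O(1/\Lambda_0)$ we may replace $\e(\Phi(x))$ by $\E_{v\le H}\e(\Phi(x+v))$. The Taylor polynomial of degree $4l$ at $x$ approximates $\Phi(x+v)$ to within $B/F\le1/\Lambda_0$.

Let $\theta_l$ be its coefficient of $v^l$. Outside the exceptional set,
\[|\theta_l|\le BQ^{-1/2}\qquad\text{and}\qquad|\theta_l|H^l\ge\frac{F^{1/2}}{2^ll!\,\Lambda_0^D}>Q^{1/10}.\]
Hence $\norm{r\theta_l}>Q^{1/10}H^{-l}$ for $1\le r\le Q^{1/10}$. Now apply Lemma~\ref{lem_weyl} with $\Lambda=\Lambda_0$.
\end{proof}

For a nonzero vector $\theta=(\theta_0,\dots,\theta_d)\in\mathbb R^{d+1}$, write
\[\Phi_\theta=\sum_{k=0}^d\theta_kf_k,\qquad F(\theta)=\max_k|\theta_k|XN^{-k}.\]

\begin{lemma}\label{lem_sublevel}
Suppose that the maximum $F=F(\theta)$ is attained at $k_0$, and let $0\le l\le d-k_0$. Then $|\Phi_\theta^{(l)}(x)|\ge\Lambda_0^{-D}FN^{-l}$ for all but at most $N/\Lambda_0$ integers $x\in(N,2N]$.
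\end{lemma}
\begin{proof}
For $1\le t\le2$ we have
\[N^lF^{-1}\Phi_\theta^{(l)}(Nt)=t^{\beta-d-l}\bigl(P(t)+\rho_1(t)\bigr),\]
where $P(t)=\sum_{i\le d}c_it^i$ comes from $t^\beta$ and $\rho_1$ comes from $\rho$. The derivatives of $\rho_1$ of order at most $d$ are bounded by $e^{D^2-D^3}$. Moreover,
\[|c_{d-k_0}|=\frac1{k_0!}\prod_{0\le i<k_0+l}|\beta-i|\ge\frac{\delta^d}{d!}.\]
Choose $j$ so that $|c_j|(6d)^j$ is maximal. Since $\binom ij\le d^{i-j}$, we have $|P^{(j)}|/j!\ge|c_j|/2$ on $[1,2]$. Hence $|(P+\rho_1)^{(j)}|/j!\ge e^{-D^2}$ there.

Suppose that there are more than $N/\Lambda_0$ exceptional $x$. Then we can choose $j+1$ of them for which the points $t=x/N$ are at mutual distance at least $1/(2d\Lambda_0)$. The divided difference of $P+\rho_1$ at these points has modulus at most
\[(d+1)(2d\Lambda_0)^d\,2^{3d+1}\Lambda_0^{-D}<e^{-D^2}.\]
This contradicts the mean value theorem for divided differences.
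\end{proof}

For $1\le j\le d$, we call $\theta$ \emph{$j$-regular} if
\[\max_k|\theta_k|\le1/Q,\qquad F(\theta)\ge QU^{-j},\qquad F(\theta)\notin(1/Q,Q).\]

\begin{proposition}\label{prp_sums}
\begin{enumerate}
\item[(a)] If $\max_k|\theta_k|\le Q^{-2/3}$ and $F(\theta)\ge Q$, then $|\E_x\e(\Phi_\theta(x))|\ll1/\Lambda_0$.
\item[(b)] Let $\theta$ be $j$-regular. For each $x$, let $P_x(M)$ be a real polynomial of degree at most $d$ in which $M^j$ has the coefficient $\Phi_\theta(x)$. Then $\E_x|\E_M\e(P_x(M))|\ll B^{-10}$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) With $k_0$ as above and $l=d-k_0$, we have $F(\theta)\le BQ^{-2/3}N^l$. In particular $l\ge1$. Apply Lemmas~\ref{lem_test} and~\ref{lem_sublevel}.

(b) Put $R_0=\Lambda_0^{1/2}$. If $|\E_M\e(P_x(M))|\ge B^{-10}$, then Lemma~\ref{lem_weyl} gives
\begin{equation}\label{eq_major}
\norm{r\Phi_\theta(x)}\le R_0U^{-j}\quad\text{for some }1\le r\le R_0.
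\end{equation}
Suppose first that $F(\theta)\le1/Q$. Then $|r\Phi_\theta(x)|<1/2$, so~\eqref{eq_major} implies $|\Phi_\theta(x)|\le R_0F(\theta)/Q$. By Lemma~\ref{lem_sublevel} with $l=0$, this holds for a proportion at most $1/\Lambda_0$ of the $x$.

Suppose next that $F(\theta)\ge Q$. For each $r$ we apply~\eqref{eq_count} with $R=\lfloor\Lambda_0\rfloor$, and part~(a) to the vectors $hr\theta$. This shows that~\eqref{eq_major} holds for a proportion $O(R_0/\Lambda_0)$ of the $x$.
\end{proof}

\section{Prescribing zeros}\label{sec_weight}
\subsection{Retained and discarded blocks}
For $1\le b\le J$, \emph{block $b$} consists of the digits with indices in $[\kappa(b-1),\kappa b)$. Since $f<G^J$,
\[\s_q(\lfloor f(n)\rfloor)=\sum_{b=1}^J\s^\kappa\bigl(f(n)/G^b\bigr).\]
We define the sets of \emph{critical scales} and of \emph{test scales} by
\[
\mathcal S=\{1\}\cup\{XN^{-k}U^j:0\le j\le k\le d\},\qquad
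\mathcal T=\{XN^{-5/4-i/(2D^3)}:0\le i\le D^3\}.
\]
Any two of the numbers $XN^{-k}U^j$ differ by a factor of at least $U$. A test scale differs from every critical scale by a factor of at least $N^{1/5}$.

Fix $T\in\mathcal T$. Call block $b$ \emph{retained} if $G^b\in[S/Q^3,SQ^3]$ for some $S\in\mathcal S\cup\{T\}$. Blocks with $G^b>XQ^3$ contain only zeros and are ignored. All other blocks are \emph{discarded}. They satisfy $Q^3<G^b<X/Q^3$.

The retained blocks form $O(d^2)$ maximal \emph{runs} $b_0<b\le b_1$, each with $G^{b_1-b_0}\le Q^{13}$. For each run, either $b_0=0$ or block $b_0$ is discarded. The run around $T$ is the \emph{test run}. The other runs do not depend on $T$.

\subsection{The weight}
Consider the triples $(j,k,z)$ for which
\begin{equation}\label{eq_triples}
1\le j\le k\le d,\qquad z=b-a_{\iota(b)}-a_{i_2}-\dots-a_{i_j}
\end{equation}
with some discarded block $b$ and some $i_2,\dots,i_j$. Since $G^b/Q\le G^z\le G^b$, we have $G^z>Q^2$ and
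\begin{equation}\label{eq_avoid}
G^z\notin[S/Q^2,SQ^2]\qquad\text{for all }S\in\mathcal S\cup\{T\}.
\end{equation}
Let $\mathcal Z$ be the set of these triples with $G^z<XN^{-k}U^j$. For the others, \eqref{eq_avoid} gives $|f_k(x)M^jG^{-z}|\le BQ^{-2}\le G^{-4}$ whenever $M\le U$. Lemma~\ref{lem_cover} and~\eqref{eq_sizes} show that $|\mathcal Z|\le J$ and
\begin{equation}\label{eq_cost}
G^{4|\mathcal Z|}\le N^{O(d^5(\log K)/K)}\le B.
\end{equation}

Let $\varphi(\theta)=G^4\max(0,1-G^4\norm\theta)$. Its Fourier coefficients are nonnegative and sum to $G^4$. Also $\hat\varphi(0)=1$ and $\hat\varphi(h)\le G^8/(\pi h)^2$ for $h\ne0$. For $\xi\in\mathbb Z^{\mathcal Z}$ put
\[\eta_{jk}(\xi)=\sum_{z:\,(j,k,z)\in\mathcal Z}\xi_{jkz}G^{-z},\qquad\eta_j(\xi)=(\eta_{jk}(\xi))_{0\le k\le d},\]
where empty sums are zero. We define
\begin{equation}\label{eq_W}
W(x,M)=W_T(x,M)=\frac1{w_0}\prod_{(j,k,z)\in\mathcal Z}\varphi\Bigl(\frac{f_k(x)M^j}{G^z}\Bigr)
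=\sum_\xi w(\xi)\e\Bigl(\sum_{j=1}^dM^j\Phi_{\eta_j(\xi)}(x)\Bigr).
\end{equation}
Here $w(\xi)=w_0^{-1}\prod\hat\varphi(\xi_{jkz})\ge0$. The constant $w_0\ge1$ is chosen so that the $\xi$ for which all $\eta_j(\xi)$ vanish have total weight $1$.

By~\eqref{eq_cost}, $0\le W\le\sum w(\xi)\le B$. Furthermore,
\begin{equation}\label{eq_zeros}
W(x,M)>0\quad\Longrightarrow\quad\norm{f_k(x)M^jG^{-z}}\le G^{-4}\text{ for all triples \eqref{eq_triples}}.
\end{equation}
Call $\xi$ \emph{small} if all its entries are at most $B^5$ in absolute value. The remaining $\xi$ have total weight at most $JG^8B^{-4}\le B^{-3}$.

We will use the following observation. Let $\eta=\sum_z\zeta_zG^{-z}$ with integers $\zeta_z$ such that $\sum|\zeta_z|\le2B^6$. If none of the $G^z$ that occur lies in $[S/Q^2,SQ^2]$, then
\begin{equation}\label{eq_gap}
S|\eta|\notin(1/Q,Q).
\end{equation}
Indeed, the terms with $G^z<S/Q^2$ add up to $0$ or to a number of modulus at least $Q^2/S$. The other terms contribute at most $2B^6/(SQ^2)$.

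It follows that, \emph{for small $\xi$, every nonzero $\eta_j(\xi)$ is $j$-regular}. The first condition holds because $G^z>Q^2$. The second holds because $G^z<XN^{-k}U^j/Q^2$. The third is~\eqref{eq_gap} with $S=XN^{-k}$.

\subsection{Two properties of the weight}
Let $z_*$ be the block with $G^{z_*-1}<T\le G^{z_*}$. It lies in the test run.

\begin{proposition}\label{prp_weight}
\begin{enumerate}
\item[(a)] For every integer $0\le u\le B$,
\[\E_n\bigl|\E_MW(n-Mu,M)-1\bigr|\ll B^{-3}.\]
In particular, $\E_x\E_MW(x,M)\le2$.
\item[(b)] Let $v_1,\dots,v_K$ be integers with $0<|v_i|<Y$, and let $R\le G^{1/2}$ be a positive integer. Let $\mathcal Q\subseteq(\mathbb R/\mathbb Z)^{K+1}$ be a cube of side $1/R$. Then
\[
\E_x\E_MW(x,M)\,\mathbf 1_{\mathcal Q}\Bigl(\frac{f_1(x)}{G^{z_*}}\bigl(1,Mv_1G^{a_1},\dots,Mv_KG^{a_K}\bigr)\Bigr)\le2(3/R)^{K+1}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
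(a) In~\eqref{eq_W}, the terms for which all $\eta_j$ vanish contribute exactly $1$. Consider any other small $\xi$, and let $j$ be minimal with $\eta_j\ne0$. Expand each $f_k(n-Mu)$ about $n$ to degree $d-k$. With an error $O(N^{-1/2})$, the phase becomes a polynomial of degree at most $d$ in $M$. The expansion only raises the powers of $M$, so the coefficient of $M^j$ is $\Phi_{\eta_j}(n)$. By Proposition~\ref{prp_sums}(b), these terms contribute $O(B\cdot B^{-10})$ in total. The $\xi$ that are not small contribute at most $B^{-3}$.

(b) By~\eqref{eq_fejer}, $\mathbf 1_{\mathcal Q}$ is at most $(3/R)^{K+1}$ times a product of $K+1$ translated Fej\'er kernels. The moduli of the Fourier coefficients of this product sum to $R^{K+1}\le B$. A frequency $(h_0,\dots,h_K)$ contributes the phase
\[(h_0+\zeta M)f_1(x)G^{-z_*},\qquad\zeta=\sum_{i=1}^Kh_iv_iG^{a_i},\qquad|\zeta|\le B.\]
Since $|h_iv_i|<G$, we have $\zeta=0$ only if $h_1=\dots=h_K=0$.

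Multiply by~\eqref{eq_W}. The $\xi$ that are not small contribute at most $B^{-2}$. For small $\xi$, the entry $\eta_{11}$ is replaced by $\eta_{11}+\zeta G^{-z_*}$. By~\eqref{eq_gap} with $S=T$, this is nonzero if $\zeta\ne0$. The modified vector $\eta_1$ is still zero or $1$-regular, because $Q^2<G^{z_*}<X/N$ and $G^{z_*}$ is far from all critical scales.

Proposition~\ref{prp_sums}(b) therefore bounds the mean of the exponential by $O(B^{-10})$, unless $\zeta$ and all $\eta_j$ vanish. In that case Proposition~\ref{prp_sums}(a) gives the same bound, unless $h_0=0$ as well. The terms that are left have total weight at most $1$. So the mean of $W$ times the product of kernels is at most $1+O(B^{-2})$.
\end{proof}

\section{Discarding blocks}\label{sec_discard}
Call $n\in(N,2N]$ \emph{safe} if, for all $0\le\nu<\ell$,
\[\norm{f(n+\nu)}\ge1/B\qquad\text{and}\qquad\norm{f(n+\nu)/G^b}\ge1/G\quad\text{whenever }Q^2\le G^b\le X/Q^2.\]
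This notion does not depend on $T$. Apply~\eqref{eq_count} with $R=\lfloor G/2\rfloor$, together with Proposition~\ref{prp_sums}(a). We find that the number of unsafe $n$ is at most
\begin{equation}\label{eq_unsafe}
\ell\mathcal E+O(\ell JN/G).
\end{equation}

Next we smooth the contribution of the retained blocks. For a run $b_0<b\le b_1$, put $\lambda=\kappa(b_1-b_0)$. Let $\psi_\nu$ be the convolution of the step function $\e(\alpha_\nu\s^\lambda(\theta))$ with $\mathcal K_R$, where $R=\lceil q^\lambda B^2\rceil$. This is a trigonometric polynomial of degree less than $R$, and $|\psi_\nu|\le1$. By~\eqref{eq_fejer},
\begin{equation}\label{eq_smooth}
\psi_\nu(\theta')=\e(\alpha_\nu\s^\lambda(\theta))+O(1/B)\qquad\text{if }\norm{q^\lambda\theta}\ge1/B\text{ and }|\theta'-\theta|\le q^{-\lambda}/(2B).
\end{equation}
In particular, $\psi_\nu$ differs from the step function by $O(1/B)$ in $L^1$. Define
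\[
\Psi(x,M,u)=\prod_{\text{runs}}\ \prod_{0\le\nu<\ell}\psi_\nu\Bigl(G^{-b_1}\sum_{k}f_k(x)(Mu+\nu)^k\Bigr).
\]
Here $\psi_\nu$ and $b_1$ depend on the run. The index $k$ ranges over $\{0,1\}$ for the test run, and over $\{0,\dots,d\}$ for every other run. Finally, put
\begin{align*}
\mathcal B_T(x,M)&=\E_{y^0,y^1}\prod_{\omega\in\{0,1\}^K}\mathcal C^{|\omega|}\Psi\bigl(x,M,u(y^\omega)\bigr),\\
\Err_T(n)&=\E_y\bigl|\E_MW_T(n-Mu(y),M)-1\bigr|.
\end{align*}
A \emph{short interval} is a set of the form $I=\{x_0+1,\dots,x_0+H\}\subseteq(N,2N]$, where $x_0$ is an integer and $H=\lfloor N^{1/2}\rfloor$.

\begin{proposition}\label{prp_discard}
For every short interval $I$ and every $T\in\mathcal T$,
\begin{align*}
\Bigl|\sum_{n\in I}g(n)\Bigr|\le{}&\sum_{x\in I}\E_MW_T(x,M)\,\mathcal B_T(x,M)^{2^{-K}}+2\,\#\{n\in I:n\text{ unsafe}\}\\
&+O\Bigl(HB^{-1/2}+\sum_{n\in I}\Err_T(n)\Bigr).
\end{align*}
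\end{proposition}
\begin{proof}
Suppose that $W(x,M)>0$ and that $n=x+Mu(y)$ is safe. By~\eqref{eq_deriv},
\begin{equation}\label{eq_taylor}
f(x+h)=\sum_{k=0}^df_k(x)h^k+O(N^{-2/3})\qquad(0\le h\le UB).
\end{equation}
Let $b$ be a discarded block and $i=\iota(b)$. Write $u=u(y)$ and $u'=u-y_iG^{a_i}$. Then
\[
f(x+Mu+\nu)-f(x+Mu'+\nu)=\sum_{1\le j\le k\le d}\binom kj\nu^{k-j}f_k(x)M^j(u^j-u'^j)+O(N^{-2/3}).
\]
Every monomial of $u^j-u'^j$ contains the factor $y_iG^{a_i}$. After division by $G^b$, the sum is therefore an integer combination of the numbers $f_k(x)M^jG^{-z}$ with $(j,k,z)$ as in~\eqref{eq_triples}. The coefficients are nonnegative and add up to at most $d(KY+\ell)^d\le G$. By~\eqref{eq_zeros},
\[\bigl\lVert\bigl(f(n+\nu)-f(x+Mu'+\nu)\bigr)/G^b\bigr\rVert\ll G^{-3}.\]
Since $n$ is safe, $f(n+\nu)/G^b$ is at distance at least $G^{-2}$ from the multiples of $1/G$. Hence $f(n+\nu)$ and $f(x+Mu'+\nu)$ have the same digits in block $b$. The second of these numbers does not depend on $y_i$.

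For the retained runs we use~\eqref{eq_smooth} with $\theta=f(n+\nu)/G^{b_1}$. Safety gives $\norm{q^\lambda\theta}\ge1/B$. The Taylor error in $\theta$ is at most $q^{-\lambda}N^{-1/5}$. For the test run this holds because $G^{b_0}\ge XN^{-7/4}Q^{-4}$, and for the other runs it follows from~\eqref{eq_taylor}. We obtain
\begin{equation}\label{eq_factor}
g(n)=\tilde g(x,M,y)+O(B^{-1/2}),\qquad\tilde g(x,M,y)=\Psi(x,M,u(y))\prod_{i=1}^Kg_i(x,M,y),
\end{equation}
where
\[
g_i(x,M,y)=\prod_{\substack{b\text{ discarded}\\\iota(b)=i}}\ \prod_{0\le\nu<\ell}
\e\Bigl(\alpha_\nu\s^\kappa\bigl(G^{-b}f(x+M(u(y)-y_iG^{a_i})+\nu)\bigr)\Bigr).
\]
The function $g_i$ does not depend on $y_i$, and $|\tilde g|\le1$ everywhere.

Now insert the factor $\E_M\E_yW(n-Mu(y),M)$, which is within $\Err_T(n)$ of $1$, into the sum over $n\in I$. Use~\eqref{eq_factor} for safe $n$, and $|g-\tilde g|\le2$ for unsafe $n$. Then substitute $x=n-Mu(y)$. Moving the range of $x$ back to $I$ costs $O(UB^2)$, since $W\le B$. Up to the stated errors, the sum equals
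\[\sum_{x\in I}\E_MW(x,M)\,\E_y\tilde g(x,M,y).\]
Lemma~\ref{lem_box} completes the proof.
\end{proof}

\section{Isolating the test run}\label{sec_test}
\subsection{Choosing the test scale}
Fix a short interval $I=\{x_0+1,\dots,x_0+H\}$. Let $\vartheta$ be the vector with entries $f_{k+2}(x_0)/G^{b_1}$, where $0\le k\le d$ and $b_1$ ranges over the upper ends of the runs other than the test run. It has at most $D^3$ entries, and it does not depend on $T$. Put
\[V=U^{D^7}\le N^{D^{-7}},\qquad\mu_T=\frac X{N^2T}\in[N^{-3/4},N^{-1/4}].\]
Call $T$ \emph{resonant} for $I$ if there is an integer vector $\mathbf m$, with entries at most $V^2$ in absolute value, such that
\[V^{-3}\mu_T\le\norm{\mathbf m\cdot\vartheta}\le V^3\mu_T.\]

\begin{lemma}\label{lem_resonant}
At least one $T\in\mathcal T$ is not resonant for $I$.
\end{lemma}
\begin{proof}
Otherwise we have $D^3+1$ vectors $\mathbf m_T$ in a space of dimension at most $D^3$. By Cramer's rule there is a nontrivial integer relation $\sum c_T\mathbf m_T=0$ with $|c_T|\le V^{3D^3}$. Let $\varepsilon_T$ be the difference between $\mathbf m_T\cdot\vartheta$ and the nearest integer. Then $\sum c_T\varepsilon_T$ is an integer of modulus less than $1$, so it is zero.

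On the other hand, distinct values of $\mu_T$ differ by a factor of at least $N^{1/(2D^3)}>D^3V^{3D^3+6}$. Among the $T$ with $c_T\ne0$, the one with the largest $\mu_T$ therefore gives a term that exceeds all the others together. This is a contradiction.
\end{proof}

\subsection{Averaging over the test run}
In the rest of this section, $b_0$, $b_1$ and $\lambda$ refer to the test run. Let $\Gamma_T(x,M,y^0,y^1)$ be the integral~\eqref{eq_Gamma} with
\begin{equation}\label{eq_Delta}
\Delta_0=f_1(x)/G^{b_1},\qquad\Delta_i=M(y_i^1-y_i^0)G^{a_i}\Delta_0\quad(1\le i\le K).
\end{equation}

\begin{proposition}\label{prp_isolate}
If $T$ is not resonant for $I$, then
\[
\sum_{x\in I}\E_MW_T\,\mathcal B_T\le\sum_{x\in I}\E_MW_T\cdot\bigl(\E_{y^0,y^1}|\Gamma_T|+B^{-1/2}\bigr)+O(H/B).
\]
\end{proposition}
\begin{proof}
Fix $y^0$ and $y^1$. The product $\prod_\omega\mathcal C^{|\omega|}\Psi(x,M,u(y^\omega))$ is the value of a trigonometric polynomial $\Pi$ at the following $O(d^4)$ arguments:
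\begin{itemize}
\item the three numbers $f(x)/G^{b_1}$, $f_1(x)/G^{b_1}$ and $Mf_1(x)/G^{b_1}$;
\item the numbers $M^jf_k(x)/G^{b}$, where $0\le j\le k\le d$ and $b$ is the upper end of another run.
\end{itemize}
The coefficients of $\Pi$ do not depend on $x$ or $M$, and $|\Pi|\le1$ on the whole torus. In each variable the degree is at most $2^K\ell\cdot2Q^{13}B^2\cdot B^d\le Q^{14}$. Hence $\Pi$ has at most $Q^{D^4}$ terms, each with a coefficient of modulus at most $1$.

Let $\Pi_0$ be the integral of $\Pi$ over its first variable. Only the factors from the test run depend on this variable. We translate it, and replace these $2^K\ell$ factors by the corresponding step functions. This gives $|\Pi_0|\le|\Gamma_T|+B^{-1/2}$. It remains to prove
\begin{equation}\label{eq_remains}
\sum_{x\in I}\E_MW\cdot(\Pi-\Pi_0)\ll H/B.
\end{equation}

Expand $W$ by~\eqref{eq_W}. The $\xi$ that are not small contribute $O(HB^{-3})$. For small $\xi$ we also expand $\Pi-\Pi_0$. The moduli of the resulting coefficients sum to at most $BQ^{D^4}$. Each term has a phase
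\[\Phi(x,M)=\sum_{j=0}^dM^j\Phi_j(x),\]
where $\Phi_j$ is a combination of $f_0,\dots,f_d$ with coefficients of modulus at most $Q^{15}$. The weight does not contribute to $\Phi_0$. Therefore
\begin{equation}\label{eq_second}
\tfrac12\Phi_0''(x_0)=\chi+\mathbf m'\cdot\vartheta,\qquad\chi=\bigl(h_0f_2(x_0)+3h_1f_3(x_0)\bigr)G^{-b_1},
\end{equation}
where $h_0\ne0$ and $h_1$ are integers of modulus at most $Q^{14}$, and $\mathbf m'$ is an integer vector with entries at most $Q^{15}$ in absolute value. By~\eqref{eq_deriv},
\[Q^{-4}\mu_T\le|\chi|\le Q^{15}\mu_T.\]

We claim that $|\sum_{x\in I}\e(\Phi(x,M))|\ge2H/U$ holds for at most $d$ values of $M\le U$. Suppose that it holds for distinct $M_0,\dots,M_d$. Write $x=x_0+v$ and expand in $v$ to degree $2d+4$. The error is $O(1/N)$. The coefficient of $v^2$ is
\[P(M)=\tfrac12\sum_{j=0}^dM^j\Phi_j''(x_0).\]
Lemma~\ref{lem_weyl} with $\Lambda=U$ gives positive integers $r_i\le U^{D^6}$ with $\norm{r_iP(M_i)}\le U^{D^6}H^{-2}$. By Lagrange interpolation,
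\[P(0)=\sum_iP(M_i)\prod_{j\ne i}\frac{M_j}{M_j-M_i}.\]
So the integer $r=\prod_ir_i\prod_{i<j}|M_i-M_j|$ satisfies $r\le V$ and $\norm{rP(0)}\le VH^{-2}\le2V/N$. Now $P(0)$ is the number~\eqref{eq_second}, and $\mu_T/V\le|r\chi|\le V^2\mu_T$. The vector $\mathbf m=r\mathbf m'$ thus shows that $T$ is resonant. This contradiction proves the claim.

The small $\xi$ therefore contribute $O(BQ^{D^4}dH/U)$ to~\eqref{eq_remains}. Since $U=\lfloor Q^{D^5}\rfloor$, this is $O(H/B)$.
\end{proof}

\begin{proposition}\label{prp_gamma}
Put $\sigma_1=\gamma^2(q\ell)^{-D^{40}}$. For every $T\in\mathcal T$,
\[\E_x\E_MW_T\cdot\E_{y^0,y^1}|\Gamma_T|\ll3^KN^{-\sigma_1}.\]
\end{proposition}
\begin{proof}
The pairs $(y^0,y^1)$ with $y_i^0=y_i^1$ for some $i$ contribute at most $2K/Y\ll KN^{-\sigma_1}$. Fix any other pair, and put $v_i=y_i^1-y_i^0$.

Let $p$ be given by~\eqref{eq_p}, so that $q^p\le(q\ell)^D$. Put $n_0=\lfloor\kappa/(2p)\rfloor$ and $R=q^{pn_0}\le G^{1/2}$. Consider the $n_0$ consecutive segments that follow position $\kappa(b_1-z_*)$. They lie in $\{1,\dots,\lambda\}$, because block $z_*$ belongs to the test run.

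Prescribing the digits of all the numbers~\eqref{eq_Delta} on these segments amounts to placing the point in Proposition~\ref{prp_weight}(b) in a cube of side $1/R$. Under the weight $W$, the joint distribution of these digits is thus at most $2\cdot3^{K+1}$ times the uniform distribution.

Under the uniform distribution, each segment satisfies the condition of Lemma~\ref{lem_carry} with probability $q^{-p(K+1)}$, independently of the others. Hence
\[\E_x\E_MW\,|\Gamma_T|\le2\cdot3^{K+1}\bigl(1-2\gamma^2q^{-p(K+2)}\bigr)^{n_0}.\]
Since $n_0\ge(\log N)/(4pJ\log q)$, the last factor is at most $N^{-\sigma_1}$.
\end{proof}

\section{Completing the proofs}\label{sec_finish}
\subsection{Proof of Proposition~\ref{prp_main}}
Split $I_0$ into short intervals and a remainder of fewer than $H$ integers. For each short interval $I$, choose a scale $T(I)$ that is not resonant, by Lemma~\ref{lem_resonant}.

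Sum Proposition~\ref{prp_isolate} over $I$. The summands on its right hand side are nonnegative, so for each of the $D^3+1$ scales we may extend the sum to all $x\in(N,2N]$. Propositions~\ref{prp_gamma} and~\ref{prp_weight}(a) then give
\[
\sum_I\sum_{x\in I}\E_MW_{T(I)}\mathcal B_{T(I)}\ll D^33^KN^{1-\sigma_1},\qquad
\sum_I\sum_{x\in I}\E_MW_{T(I)}\ll D^3N.
\]
In the same way, $\sum_I\sum_{n\in I}\Err_{T(I)}(n)\ll D^3NB^{-3}$. By Proposition~\ref{prp_discard}, H\"older's inequality, and~\eqref{eq_unsafe},
\[
\Bigl|\sum_{n\in I_0}g(n)\Bigr|\le2\ell\mathcal E+O\bigl(D^3N^{1-2^{-K}\sigma_1}+\ell JN/G+NB^{-1/2}\bigr).
\]
The error term is $O(\ell JN^{1-\sigma_2})$ with $\sigma_2=\gamma^2(q\ell)^{-D^{41}}$. By~\eqref{eq_large} we have $N^{\sigma_2-\sigma}\ge\exp((q\ell)^{D^{49}})$, so the error is at most $N^{1-\sigma}$. \qed

\subsection{Proof of Theorem~\ref{thm_poly}}
We may assume $\sigma\log x\ge1$. We detect the congruences by additive characters, that is, we take $\alpha_\nu=h_\nu/m$ with $0\le h_\nu<m$. The trivial character gives the main term. For any other character we delete the trailing zeros of $(h_\nu)$. This can only decrease $\ell$, and afterwards $\gamma\ge1/m$.

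Let $N\in[x^{1/2},x]$ be a power of $2$, and let $a\ge1/d!$ be the leading coefficient of $P$. The function $f=P+1/2$ satisfies~\eqref{eq_hyp} with $\beta=d$ and $X=aN^d$, because $|\rho^{(k)}|\le e^{D^2}N^{\delta-1}$. Also $\mathcal E=0$. Summing Proposition~\ref{prp_main} over these $N$, and estimating the first $O(x^{1/2})$ terms trivially, we obtain $O(x^{1-\sigma})$. \qed

\subsection{Proof of Theorem~\ref{thm_super}}
Now $q,m,\ell$ and $c$ are fixed, and $N\to\infty$. Put $L=\log N$. By the same use of characters, it suffices to show that the relevant sums over subintervals of $(N,2N]$ are $o(N)$. We will have $d\ll(\log L)^c$, and therefore $D^{50}=o(\log L)$. Thus $\sigma=L^{-o(1)}$, condition~\eqref{eq_large} holds, and $N^{1-\sigma}=o(N)$.

The exponent $\lfloor A(n)\rfloor$ changes at most once on $(N,3N]$. So the statement for $n^{\lfloor A(n)\rfloor}$ follows from Proposition~\ref{prp_main} with $f(x)=x^d+1/2$.

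\subsubsection{Verifying the hypotheses}
Let $f(x)=x^{A(x)}=\exp(\phi(\log x))$, where $\phi(u)=u(\log u)^c$. Put
\[X=f(N),\qquad\beta=\phi'(L)=A(N)+c(\log L)^{c-1},\qquad\varepsilon=\phi''(L)=L^{-1+o(1)}.\]
Let $d\ge2$ be the least integer with $\beta\le d+(C_0d)^{-32}$. For large $N$, minimality gives $\beta>d-1+\delta$. Also $N^2\le X\le N^\beta\le N^{d+\delta}$.

For complex $t$ within distance $1/4$ of $[1/2,3]$, Taylor's formula for $\phi$ gives
\begin{equation}\label{eq_model}
f(Nt)/X=t^\beta\bigl(1+\tfrac12\varepsilon\log^2t\bigr)+O(L^{-2+o(1)}).
\end{equation}
By Cauchy's estimate, differentiating up to $D$ times costs a factor $D!\,4^D=L^{o(1)}$. Hence $|\rho^{(k)}|\le L^{-1+o(1)}\le e^{-D^3}$, and~\eqref{eq_hyp} holds.

\subsubsection{The term $\mathcal E$}
It remains to show that $\mathcal E=o(N)$. Put $l=d+1$ and $\Omega(\beta)=\beta(\beta-1)\cdots(\beta-d)$. Differentiating~\eqref{eq_model}, we obtain
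\[
N^lf^{(l)}(Nt)/X=t^{\beta-l}P(\log t)+O(L^{-2+o(1)}),\qquad
P(w)=\Omega+\tfrac12\varepsilon\bigl(\Omega''+2\Omega'w+\Omega w^2\bigr).
\]
Let $i\in\{d-1,d\}$ be an integer nearest to $\beta$, and write $\Omega=(\beta-i)\Omega_1$. Then $|\Omega_1|\ge1/2$ and $|\Omega_1'/\Omega_1|\le2d$. If $|\beta-i|\ge1/(4d)$, then $|\Omega|\ge1/(8d)$. Otherwise $|\Omega'|\ge1/4$.

In both cases, a nonconstant coefficient of $P$ has modulus at least $L^{-1-o(1)}$. The $t\in[1,2]$ with $|P(\log t)|\le L^{-3/2}$ therefore form at most two intervals, of total length $o(1)$. Outside these intervals, $|f^{(l)}(Nt)|\ge L^{-2}XN^{-l}$.

Lemma~\ref{lem_test} with $F=X$ now gives $\E_n\e(hf(n))=o(1)$ for each fixed integer $h\ne0$. By~\eqref{eq_count}, $\mathcal E=o(N)$. \qed

\section*{Final remarks}
\begin{enumerate}
\item We made no attempt to optimize the exponent $50$. Most of it comes from the generous separation of the parameters $B$, $Q$, $U$ and $N$.
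\item Each application of the Cauchy--Schwarz inequality halves the exponent that is saved. An argument with at least $d$ such applications gives nothing once $2^d$ exceeds $\log N$. This is the familiar limit of Weyl differencing, and our range of degrees is a fixed power of it. We do not know whether $\sigma$ in Theorem~\ref{thm_poly} can be taken to be a negative power of $d$. A result of that strength would be the natural approach to $\mathsf t(\lfloor\exp((\log n)^{1+c})\rfloor)$ for small $c>0$.
\end{enumerate}

\end{document}
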